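\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\ALG}{\mathsf{ALG}}
\newcommand{\cost}{\mathsf{cost}}
\newcommand{\len}{\mathsf{len}}
\newcommand{\score}{\mathsf{score}}
\newcommand{\Chase}{\textsf{Chase}}
\newcommand{\wtd}{\textsc{Weighted $k$-Server}}
\newcommand{\kser}{\textsc{$k$-Server}}

\begin{document}

\title{A Sharp Resource Augmentation Threshold\\ for the \wtd{} Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the online weighted $k$-server problem with resource augmentation. Without augmentation, its deterministic competitive ratio on general metrics is a tower of height about $k$. We show that if there are $\ell$ distinct weights, the problem has a sharp threshold at augmentation factor $\ell$. With $(1-\eps)\ell$-augmentation, every deterministic algorithm has ratio exponential in $k$, even on the uniform metric. With $(1+\eps)\ell$-augmentation, we give a deterministic polynomial-time algorithm that is $O(\ell\log^4 k)$-competitive on \emph{every} metric space, for any constant $\eps>0$. For arbitrary weights, $O(\log k)$ copies of each server give ratio $O(\log^5 k)$, whereas with $\frac1{10}\log_2 k$ copies the ratio is still at least $\exp(k^{1/3})$.

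\medskip
On the uniform metric, we show that the optimal ratio above the threshold is $\Theta(\ell)$ for deterministic algorithms and $\Theta(\log\ell)$ for randomized algorithms. Both lower bounds hold for any amount of augmentation. This answers a question of Gupta, Kumar and Panigrahi in the negative.
\end{abstract}

\section{Introduction}

In the \kser{} problem of Manasse et al.~\cite{MMS90}, points of a metric space are requested one at a time, and each request must be visited by one of $k$ servers before the next is revealed. The cost is the total distance traveled. Recent preprints give the optimal competitive ratios: $k$ for deterministic algorithms~\cite{CKZ26} and $\Theta(\log^2k)$ for randomized ones~\cite{Ope26}. In the \wtd{} problem, each server has a positive weight, which it pays per unit of distance.

Weights make the problem far harder. On the uniform metric, Fiat and Ricklin~\cite{FR94} gave a deterministic algorithm whose ratio is doubly exponential in $k$, and Bansal, Eli\'a\v{s} and Koumoutsos~\cite{BEK17} showed this to be necessary. The randomized ratio there is $\exp(\Theta(k))$: the lower bound is due to Ayyadevara and Chiplunkar~\cite{AC21}, and the upper bound to Hwang~\cite{Hwa26}, building on Bijoy, Mondal and Chiplunkar~\cite{BMC26}. On general metrics, a ratio depending only on $k$ was obtained very recently by Bienkowski~\cite{Bie26} and by Celli et al.~\cite{CCD26}. The latter also proved that the deterministic ratio is at least a tower of twos of height $k-1$.

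The classical response to such lower bounds is \emph{resource augmentation}~\cite{ST85}, which gives the algorithm more servers than the optimum. Gupta, Kumar and Panigrahi~\cite{GKP23} brought this approach to \wtd{}, asking for efficient algorithms with ratio polynomial in $k$ and $\log n$ on $n$ points, or better. For the uniform metric with $\ell$ distinct weights, they gave a randomized $O(\ell^2\log\ell)$-competitive algorithm that uses $2\ell$ times as many servers of each weight. They showed that the natural linear program has unbounded integrality gap with any augmentation factor below $\ell$. They also asked whether $O(\ell)$-augmentation allows a constant competitive ratio. We know of no published augmentation result for \wtd{} beyond the uniform metric.

This raises two questions. \emph{Do extra servers make \wtd{} tractable on arbitrary metrics? If so, how many are needed?} We show that they bring the ratio from a tower down to a polylogarithm, and we determine the augmentation factor at which this happens for deterministic algorithms.

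\subsection{Our Results}

We first show that the factor $\ell$ in the integrality gap of~\cite{GKP23} is a barrier for all deterministic online algorithms, whatever their running time.

\begin{theorem}[Below the Threshold]\label{thm:below}
Fix $\ell\ge2$ and $\eps\in(0,1)$. For infinitely many $k$, there is an instance of \wtd{} on a uniform metric, with $\ell$ weight classes, on which every deterministic online algorithm with $(1-\eps)\ell$-augmentation has competitive ratio $\exp(\Omega(k))$. The hidden constant depends on $\ell$ and $\eps$.
\end{theorem}

Our main result is that slightly more augmentation suffices on every metric space. The ratio does not depend on the weights, the number of points or the aspect ratio.

\begin{theorem}[Above the Threshold]\label{thm:main}
For every $\eps\in(0,1]$, there is a deterministic polynomial-time online algorithm for \wtd{} with $\ell$ weight classes that uses $(1+\eps)\ell$-augmentation and is $O(\eps^{-2}\,\ell\log^4(2k/\eps))$-competitive on every metric space.
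\end{theorem}

Some dependence on $k$ is necessary here. The case $\ell=1$ is the $(h,k)$-server problem (see~\cite{BEJK19}), whose deterministic ratio grows with the number of offline servers no matter how many online servers there are~\cite{BBCJ20}.

Although $\ell$ can be as large as $k$, copies of light servers can stand in for heavy ones. This leads to a threshold for arbitrary weights, tight up to a constant factor.

\begin{theorem}[Arbitrary Weights]\label{thm:copies}
Consider \wtd{} with $k\ge2$ arbitrary weights.
\begin{enumerate}[(i),nosep]
\item With $6(\lfloor\log_2k\rfloor+1)$ copies of each server, there is a deterministic polynomial-time $O(\log^5k)$-competitive algorithm on every metric space.
\item For infinitely many $k$, every deterministic algorithm with at most $\frac1{10}\log_2k$ copies of each server has ratio at least $\exp(k^{1/3})$, even on uniform metrics.
\end{enumerate}
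\end{theorem}

Finally, we return to the uniform metric and the question of~\cite{GKP23}. No amount of augmentation gives a constant ratio.

\begin{theorem}[Arbitrary Augmentation]\label{thm:any}
For all integers $\ell\ge3$ and $c\ge1$, there is an instance on a uniform metric, with $\ell$ weight classes and $k\le(8c\ell)^\ell$ servers, on which algorithms with $c$-augmentation have ratio at least $\ell/5$ if deterministic, and at least $\frac18\log_2(\ell-1)$ if randomized.
\end{theorem}

\begin{theorem}[Uniform Metric]\label{thm:uniform}
For every $\eps\in(0,1]$, on the uniform metric and with $(1+\eps)\ell$-augmentation, there is a deterministic $O(\eps^{-2}\ell)$-competitive algorithm and a randomized $O(\eps^{-2}\log(2\ell))$-competitive algorithm. Both run in polynomial time.
\end{theorem}

Theorem~\ref{thm:uniform} improves the ratio $O(\ell^2\log\ell)$ of~\cite{GKP23} exponentially while using fewer servers. Together with the reduction behind Theorem~\ref{thm:copies}(i), the last two theorems show that with a sufficiently large multiple of $\log k$ copies of each server, the randomized ratio on the uniform metric is $\Theta(\log\log k)$. (For the lower bound, take $c=\ell^2$.)

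\subsection{Our Techniques}

The lower bound of Theorem~\ref{thm:below} uses a chain of nested sets, as does the integrality gap of~\cite{GKP23}. The new point is that a random \emph{integral} solution imitates the fractional one except with exponentially small probability. Theorem~\ref{thm:any} follows by simulating Meyerson's lower bounds for the parking permit problem~\cite{Mey05} at many points at once, with heavy servers acting as long permits.

The main algorithm raises a \emph{prize} at the requested point until some weight class is ready to serve it. Each class has $m$ servers and must meet two goals. Its movement cost should be comparable to the total prize $P$. Also, no single moving server should be able to collect much more than $P/m$, beyond a multiple of the distance it travels. Above the threshold these shares add up to less than $P$ over all offline servers, so the optimum must travel to collect the rest.

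Since the second goal concerns one server at a time, we need no metric embedding. We grow the tree of the most profitable walks, much as one grows a shortest-path tree in layered graph traversal~\cite{BCR22}. On this tree we move fractional servers by an electrical flow, a piecewise-linear version of the entropic mirror descent of~\cite{BCLLM18,BCLL19}. The known analyses of these dynamics need small depth or geometrically decreasing edge lengths, and our tree has neither. The flow can then be very costly when it draws mass from nodes much deeper than the request.

Our main idea is to change the lengths. We use the prizes to define a clock. An edge gets length equal to the time it spans, multiplied by a one-sided maximal function of the speed of its walk. The Hardy--Littlewood inequality shows that this stretches walks by only a factor $O(\log m)$, up to a small additive term. The speeds increase away from the root and stay within a range polynomial in $m$. Where the speed is constant, depth is proportional to time, so the newest request is the deepest node. Changes of speed are paid for by a weighted-depth potential in the spirit of~\cite{BCLLM18}, with the logarithm of the speed as the weight. Finally, we round the fractional solution deterministically, by extending the hysteresis used in~\cite{GKP23} from single points to the edges of a tree.

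We prove the lower bounds in \S\ref{sec:below} and \S\ref{sec:any}. The algorithm for general metrics is in \S\ref{sec:general}, and those for the uniform metric are in \S\ref{sec:uniform}.

\subsection{Preliminaries}

An instance consists of a metric space $(M,d)$ and, for each \emph{weight class} $j\in[\ell]$, a number $k_j\ge1$ of servers of weight $W_j>0$. We write $k=\sum_jk_j$. Requests $\sigma_1,\sigma_2,\ldots\in M$ arrive online, and some server must occupy $\sigma_t$ before $\sigma_{t+1}$ is revealed. Moving a server of class $j$ from $a$ to $b$ costs $W_j\,d(a,b)$. In the uniform metric all nonzero distances equal $1$.

An algorithm uses \emph{$c$-augmentation} if it has at most $\lceil ck_j\rceil$ servers of class $j$ for each $j$. Let $\ALG$ be its cost, and let $\OPT$ be the optimal offline cost with the original servers. The algorithm is $\alpha$-competitive if $\E[\ALG]\le\alpha\cdot\OPT+\beta$ for some $\beta$ independent of the request sequence. Randomized algorithms face an oblivious adversary. An algorithm runs in \emph{polynomial time} if it handles request $t$ in time polynomial in $t$, the number of servers, and the bit length of $\eps$, the weights and the distances seen so far.

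\section{An Exponential Lower Bound Below the Threshold}\label{sec:below}

In this section we prove Theorems~\ref{thm:below} and~\ref{thm:copies}(ii). Both follow from the next lemma.

\begin{lemma}\label{lem:below}
Let $\ell\ge2$, $q\ge3$ and $N\ge1$ be integers, and let $\xi:=e^{-2N/(q\ell)}$. There is an instance on a uniform metric with $\ell$ classes and $Nq^\ell\le k\le2Nq^\ell$ on which every deterministic algorithm with $(1-2/q)\ell$-augmentation has ratio at least $1/(2\ell\xi)$.
\end{lemma}

For Theorem~\ref{thm:below}, take $q=\lceil2/\eps\rceil$ and let $N$ grow. For Theorem~\ref{thm:copies}(ii), take $q=4$ and $N=4^\ell$. Then $k\le2\cdot16^\ell$, so $\frac1{10}\log_2k\le\ell/2$, and the ratio $\exp(4^\ell/(2\ell))/(2\ell)$ exceeds $\exp(k^{1/3})$ for large $\ell$.

\begin{proof}[Proof of Lemma~\ref{lem:below}]
Let $n_j:=\ell Nq^j$ for $0\le j\le\ell$. The metric has $n_\ell$ points. For $j\in[\ell]$ set
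\[
k_j:=(q+1)Nq^{j-1},\qquad W_j:=R^j,\qquad\text{where } R:=\lceil k/\xi\rceil .
\]
The bounds on $k$ follow by summing. With $\delta:=1/(q\ell)$ we have $k_j/n_j=1/\ell+\delta$. Since $(1-2/q)\ell k_j\le(1-1/q)n_j$, the algorithm has at most $n_j-n_{j-1}$ servers of class $j$.

\medskip\noindent\textbf{The Requests.}
We maintain sets $M=T_\ell\supset\dots\supset T_0$ with $|T_j|=n_j$, such that $T_j$ contains no online server of class greater than $j$. Given such a set $T_j$, a suitable $T_{j-1}$ exists, because class $j$ occupies at most $n_j-n_{j-1}$ points. We request a point of $T_0$, which forces a move. If $i$ is the heaviest class that moves, we keep $T_i,\dots,T_\ell$, choose $T_{i-1},\dots,T_0$ anew, and repeat. All choices are deterministic. The algorithm pays at least $W_i$ for this request.

\medskip\noindent\textbf{The Offline Solution.}
Put $U_{\ell+1}:=M$. For $j=\ell,\dots,1$, the offline servers of class $j$ occupy a uniformly random $k_j$-subset $H_j$ of $U_{j+1}\cap T_j$, or all of this set if it is smaller. Let $U_j:=(U_{j+1}\cap T_j)\setminus H_j$. Whenever $T_j$ is chosen anew, $H_j$ is sampled anew. Thus at every request the sets $H_j$ have the distribution just described for the current chain. If the request is not covered, a server of class $1$ visits it and returns.

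By downward induction, the law of $U_j$ is invariant under permutations of $T_j$. So, given $|U_j|$, the variable $|U_j\cap T_{j-1}|$ is hypergeometric. Hoeffding's inequality for sampling without replacement~\cite{Hoe63} gives, for $2\le j\le\ell$,
\[
\Pr\Big[\frac{|U_j\cap T_{j-1}|}{n_{j-1}}>\frac{|U_j|}{n_j}+\delta\Big]\le e^{-2\delta^2n_{j-1}}\le\xi .
\]
If none of these events occurs, then $k_j/n_j=1/\ell+\delta$ yields $|U_j|/n_j\le(j-1)/\ell$ for $j=\ell,\dots,1$. In this case $U_1=\emptyset$ and the request is covered.

Hence the expected offline cost of a request and of the subsequent resampling is at most $2(\ell-1)\xi W_1+kW_i/R\le2\ell\xi W_i$. So $\OPT\le2\ell\xi\cdot\ALG+kW_\ell$, where the last term pays for the initial placement. As $\ALG$ grows without bound, the lemma follows.
\end{proof}

\section{Lower Bounds for Arbitrary Augmentation}\label{sec:any}

We now prove Theorem~\ref{thm:any}. In this section the classes are numbered $0,\dots,\ell-1$. Let $B:=8c\ell$, $W_j:=2^j$ and $k_j:=B^j$. The metric has $8c\,k_{\ell-1}$ points. Call a point \emph{free} if it holds no online server. At least three quarters of the points are always free. Moreover,
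\begin{equation}\label{eq:light}
\text{the algorithm has at most } 2cB^{j-1}=k_j/(4\ell)\text{ servers of classes below } j.
\end{equation}
Both request sequences consist of many consecutive $(\ell-1)$-phases. A \emph{$j$-phase} takes place on a set $A$ of $k_j$ points. A $0$-phase requests its single point once, and for $j\ge1$ a $j$-phase consists of $(j-1)$-phases on subsets of $A$. An offline solution can serve an entire $j$-phase at cost $W_jk_j$ by moving class $j$ onto $A$.

\subsection{Deterministic Algorithms}

Every phase starts on a set of free points. For $j\ge1$, a $j$-phase keeps starting $(j-1)$-phases as long as $A$ has at least $k_{j-1}$ free points and the algorithm has paid less than $\ell W_jk_j$ in this $j$-phase. Each request costs the algorithm at least $1$, so every phase ends.

In each $j$-phase, the algorithm either pays at least $\ell W_jk_j$, or makes at least $k_j/2$ moves with servers of class $j$ or higher. This is clear for $j=0$. For $j\ge1$ it follows from~\eqref{eq:light}, as $k_j-k_{j-1}-k_j/(4\ell)\ge k_j/2$. Let $\mu_i$ be the total number of online moves of class $i$. For every $j$,
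\[
\OPT\le W_jk_j\cdot\#\{j\text{-phases}\}\le\ALG/\ell+2W_j\sum_{i\ge j}\mu_i .
\]
Summing over $j$ and using $\sum_{j\le i}W_j\le2W_i$ gives $\ell\cdot\OPT\le5\cdot\ALG$.

\subsection{Randomized Algorithms}

For $j\ge1$, a $j$-phase now splits $A$ into $B$ sets of size $k_{j-1}$ and runs $G$ \emph{rounds}. Here $G$ is drawn independently for each phase, with $\Pr[G\ge i]=2^{1-i}$ for $i\ge1$. A round runs one $(j-1)$-phase on each of the $B$ sets. Each $(\ell-1)$-phase uses a uniformly random part of a fixed partition of $M$ into $8c$ sets of size $k_{\ell-1}$. By Yao's principle it suffices to consider a deterministic algorithm. We may assume that it is lazy, i.e., it moves a server only to the current request.

\begin{claim}
Consider a $j$-phase on a set with $f$ free points, and condition on the past. Let $\cost_j$ be the algorithm's cost in this phase when all weights are capped at $W_j$. Then $\E[\cost_j]\ge W_j\big(f-jk_j/(4\ell)\big)$.
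\end{claim}

\begin{proof}
We use induction on $j$; the case $j=0$ is clear. Let $h_i$ be the number of moves of class $j$ or higher in round $i$. By~\eqref{eq:light}, round $i$ starts with at least $f-k_j/(4\ell)-\sum_{i'<i}h_{i'}$ free points in $A$. By laziness, each stays free until its own $(j-1)$-phase begins. Raising the cap from $W_{j-1}$ to $W_j$ adds $W_{j-1}h_i$ to the cost of round $i$. So the induction hypothesis gives
\[
\E[\cost_j]\ge W_{j-1}\cdot\E\sum_{i=1}^G\Big(f-\frac{jk_j}{4\ell}-\sum_{i'<i}h_{i'}+h_i\Big).
\]
In this sum $h_i$ has coefficient $1-(G-i)$, whose expectation is zero given $G\ge i$ and the first $i$ rounds. Since $\E[G]=2$, the claim follows.
\end{proof}

In an $(\ell-1)$-phase we have $\E[f]\ge\frac34k_{\ell-1}$, so the algorithm pays at least $\frac12W_{\ell-1}k_{\ell-1}$ in expectation.

The offline solution knows $G$, and it chooses between moving class $j$ onto $A$ and recursing. Its expected cost in a $j$-phase is thus at most $b_jW_jk_j$, where $b_0=1$ and
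\[
b_j=\E\min(1,Gb_{j-1}/2)=b_{j-1}-\E\,(Gb_{j-1}/2-1)^+ .
\]
Let $b:=b_{\ell-1}$, so that $b_{j-1}\ge b>0$. Then $b_{j-1}-b_j\ge\Pr[G\ge4/b]\ge2^{-4/b}$ for each $j\ge1$. Hence $(\ell-1)2^{-4/b}\le1$, that is, $b\le4/\log_2(\ell-1)$. The ratio is at least $1/(2b)$, which proves Theorem~\ref{thm:any}.

\section{An Online Algorithm for General Metrics}\label{sec:general}

We prove the following statement. Theorem~\ref{thm:main} is the case $m_j=\lceil(1+\eps)\ell k_j\rceil$.

\begin{theorem}\label{thm:kraft}
Let $\eps\in(0,1]$. Suppose the algorithm has $m_j$ servers of class $j$, where $\sum_jk_j/m_j\le1/(1+\eps)$. Then on every metric space there is a deterministic polynomial-time algorithm with competitive ratio $O(\eps^{-2}\,\ell\log^4(\max_jm_j/\eps))$.
\end{theorem}

Each class runs its own copy of a subroutine \Chase{}. The subroutine has a parameter $\eta\in(0,\frac12]$ and controls $m\ge2$ unweighted servers, which start at a point $o$ of a metric space. It works in \emph{steps} $s=1,2,\dots$. In step $s$, the caller announces a point $r_s$ and a \emph{duration} $\tau_s>0$. It then raises a \emph{prize} continuously from $0$ to a final value $p_s\le\tau_s$ of its choice. At some moment \Chase{} may declare itself \emph{ready}. The caller must then end the step, and may order \Chase{} to move a server to $r_s$.

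A \emph{walk} is the trajectory of a single server starting at $o$. It \emph{collects} $p_s$ if it stands at $r_s$ in step $s$.

\begin{lemma}\label{lem:chase}
Let $L:=\lceil\ln(m^2/\eta)\rceil$. There is a deterministic implementation of \Chase{} such that, after any number of steps, with $P:=\sum_sp_s$ and $U:=\sum_s\tau_s$:
\begin{enumerate}[(i),nosep]
\item \emph{(Prizes)} Every walk of length $\Lambda$ collects at most $(L^2+1)\Lambda+\big((1+\eta)P+\eta U\big)/m$.
\item \emph{(Cost)} The servers have moved a total distance of $O(L^2/\eta)\cdot P$.
\end{enumerate}
\end{lemma}

We first derive the theorems from this lemma.

\begin{proof}[Proof of Theorem~\ref{thm:kraft}]
At the price of an additive constant, all online and offline servers start at one point $o$. Class $j$ runs \Chase{} with $m_j\ge2$ servers in the metric $W_j\cdot d$, with $\eta:=\eps/6$. To serve request $t$, we run steps at the point $\sigma_t$ with durations $2^{-t},2^{-t+1},2^{-t+2},\dots$. All classes see the same steps and prizes. Each prize is raised up to the duration of its step, unless some class becomes ready. When this happens, one ready class moves a server to $\sigma_t$, and we go to the next request.

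The last duration used for request $t$ equals $2^{-t}$ plus the earlier prizes for this request. Hence $U\le2P+1$. Every prize is collected by one of the offline servers. Let $L$ be the largest of the parameters of the classes. Summing Lemma~\ref{lem:chase}(i) over the offline servers gives
\[
P\le(L^2+1)\,\OPT+\sum_j\frac{k_j}{m_j}\big((1+3\eta)P+\eta\big)\le(L^2+1)\,\OPT+\frac{1+\eps/2}{1+\eps}\,P+\eta .
\]
Since $\frac{1+\eps/2}{1+\eps}\le1-\eps/4$, we obtain
\begin{equation}\label{eq:P}
P\le\frac4\eps\,(L^2+1)\,\OPT+1 .
\end{equation}
This holds after every step, with $\OPT$ the optimum for the requests revealed so far. As the durations double, each request is served after finitely many steps. By Lemma~\ref{lem:chase}(ii) the total cost is $O(\ell L^2/\eps)\cdot P$, which gives the ratio. We verify the running time in \S\ref{sec:round}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:copies}(i)]
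Sort the weights as $w_1\le\dots\le w_k$, and let $h:=\lfloor\log_2k\rfloor+1$. For $0\le i<h$, form class $i$ from the servers with index in $[2^i,2^{i+1})$, and lower their weights to $w_{2^i}$. This does not increase $\OPT$. Run Theorem~\ref{thm:kraft} with $m_i=2h\cdot2^i$ and $\eps=1$; its ratio is $O(\log^5k)$.

Class $0$ is played by $2h$ copies of server $1$. Class $i\ge1$ is played by $4h$ copies of each server with index in $[2^{i-1},2^i)$, and these have weight at most $w_{2^i}$. No server is copied more than $6h$ times.
\end{proof}

The rest of this section proves Lemma~\ref{lem:chase}.

\subsection{Pulling Mass on a Tree}\label{sec:pull}

Consider a tree with root $0$. We write $v^-$ for the parent of $v$, and identify each node $v\ne0$ with the edge $v^-v$. We write $a\prec v$ if $a$ is a proper ancestor of $v$. Edge $v$ has a \emph{length} $\lambda_v>0$. The nodes carry masses $y_v\ge0$ that sum to $m$, and $x_v:=\sum_{z\succeq v}y_z$ is the mass of the subtree of $v$. Define
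\[
c(x):=\max(1,\lceil x\rceil),\qquad c_v:=c(x_v),\qquad g(x):=\int_0^x\frac{dz}{c(z)} .
\]
The function $c$ is nondecreasing and subadditive. Also $g(x)\le x$, and $g(x)\le1+\ln x$ for $x\ge1$.

We \emph{pull} mass to a leaf $s$ with $y_s<m$ as follows. Give edge $v$ the conductance $c_v/\lambda_v$. Fix the voltage $V_s=1$, and fix $V_v=0$ at every other node with $y_v>0$. Let $V$ be harmonic at the remaining nodes, so $0\le V\le1$. Mass flows towards higher voltage:
\begin{equation}\label{eq:flow}
\lambda_v\,\dot x_v=c_v\,(V_v-V_{v^-})\qquad\text{for all }v\ne0 .
\end{equation}
Derivatives and integrals are taken with respect to the prize.

Harmonic nodes keep mass zero, and grounded nodes can only lose mass. So $\dot y_v\le0$ for all $v\ne s$, and masses stay nonnegative. It follows that $\dot x_v\ge0$ if $v\preceq s$, and $\dot x_v\le0$ otherwise. The rates change only when some $x_v$ reaches an integer or some $y_v$ reaches zero. By monotonicity this happens at most $m+2$ times per node in one pull. When $x_v$ is an integer, we compute the rates with the right limit of $c$ if $v\preceq s$, and with $c(x_v)$ otherwise. If $\dot x_v=0$, both sides of~\eqref{eq:flow} vanish for either value. Thus the motion is piecewise linear, and \eqref{eq:flow} holds at all but finitely many moments.

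We will perform a sequence of pulls. Between pulls, we may add leaves of mass zero and decrease lengths. Integrals range over all pulls, and an edge contributes only after its creation.

\begin{claim}\label{cl:abel}
Let edge $v$ start with $x_v=0$. Let $a\ge0$ be a coefficient that is constant during each pull, never increases, and starts at $a^{\rm init}$. Let $F:[0,m]\to[0,F_{\max}]$ be Lipschitz with $F(0)=0$. Then
\[
0\le\int a\,F'(x_v)\,\dot x_v\le a^{\rm init}F_{\max}.
\]
\end{claim}

\begin{proof}
Let $a_i$ be the coefficient in the $i$th of the $n$ pulls since the creation of $v$, and let $F_i$ be the value of $F(x_v)$ after it. With $F_0=a_{n+1}=0$, the integral is $\sum_ia_i(F_i-F_{i-1})=\sum_i(a_i-a_{i+1})F_i$.
\end{proof}

\begin{claim}\label{cl:root}
If all mass starts at the root, then $m\int V_0\le\int y_s$, where $s$ is the leaf currently being pulled to.
\end{claim}

\begin{proof}
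By telescoping, $\sum_{v\ne0}x_v(V_v-V_{v^-})=\sum_zy_z(V_z-V_0)=y_s-mV_0$. By~\eqref{eq:flow}, the left side is $\sum_v\lambda_vF'(x_v)\dot x_v$ for $F(x):=\int_0^xz\,dz/c(z)$. Its integral is nonnegative by Claim~\ref{cl:abel}.
\end{proof}

\subsection{The Fractional Algorithm}

Let $u_s:=\tau_1+\dots+\tau_s$ be the \emph{time} of step $s$, with $u_0:=0$ and $r_0:=o$. The nodes of our tree are $0$ and some of the steps, and node $v$ is located at the point $r_v$. Initially the tree is just the root, which has mass $m$.

Let $d_v:=d(r_{v^-},r_v)$ be the true distance covered by edge $v$. For $a\preceq v$ define
\[
\len(a,v):=\sum_{a\prec z\preceq v}d_z,\qquad\qquad \score(v):=\sum_{0\prec z\preceq v}p_z-L^2\cdot\len(0,v).
\]
Let $\rho_0:=\eta/m^2$, so that $\ln(1/\rho_0)\le L$. In step $s$, \Chase{} does the following.
\begin{enumerate}
\item \textbf{(Attach)} Call an existing node $a$ \emph{admissible} if $d(r_a,r_s)\le u_s-u_a$. If there is none, do nothing in this step. Otherwise add a leaf $s$ of mass zero, whose parent is an admissible node $a$ maximizing $\score(a)-L^2d(r_a,r_s)$.
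\item \textbf{(Stretch)} For every node $v\ne0$, recompute its \emph{speed} $\rho_v$ and its length $\lambda_v$ as
\begin{equation}\label{eq:speed}
\rho_v:=\max\Big(\rho_0,\ \max_{a\prec v}\frac{\len(a,v)}{u_s-u_a}\Big),\qquad\qquad\lambda_v:=\rho_v\cdot(u_v-u_{v^-}).
\end{equation}
\item \textbf{(Pull)} While the prize rises, pull mass to $s$. Declare ready when $y_s=1+\eta$.
\end{enumerate}
Note that the denominator in~\eqref{eq:speed} uses the current time $u_s$. Let $\rho_v^{\rm init}$ and $\lambda_v^{\rm init}$ denote the values in step $v$, when $v$ is created. The next lemma shows that the lengths are neither too small nor too large.

\begin{lemma}\label{lem:speed}
The speeds and lengths have the following properties.
\begin{enumerate}[(i),nosep]
\item \emph{(Monotonicity)} $\rho_0\le\rho_{v^-}\le\rho_v\le1$. Neither $\rho_v$ nor $\lambda_v$ increases from step to step.
\item \emph{(Domination)} In step $s$, every $a\prec s$ satisfies $\len(a,s)\le4\sum_{a\prec v\preceq s}\lambda_v$.
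\item \emph{(Stretch)} Every node $z$ satisfies $\sum_{0\prec v\preceq z}\lambda_v^{\rm init}\le\rho_0u_z+L\cdot\len(0,z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Admissibility gives $\len(a,v)\le u_v-u_a$, so $\rho_v\le1$. The rest of (i) is immediate from~\eqref{eq:speed}.

For (ii), define $f$ on the time interval $(u_a,u_s]$ by setting $f=\rho_v$ on $(u_{v^-},u_v]$ for each edge $v$ of the path from $a$ to $s$. The integral of $f$ is $\sum_v\lambda_v$. For $i\in\mathbb Z$, let group $i$ consist of the path edges $v$ with $u_s-u_{v^-}\in(2^{i-1},2^i]$, and let $D_i$ be the sum of their distances $d_v$. The edges of a nonempty group are consecutive, so its last edge $v$ has $\rho_v\ge D_i/2^i$. By (i), $f\ge D_i/2^i$ on all of $(u_{v^-},u_s]$. This contains the window $(u_s-2^{i-1},u_s-2^{i-2}]$, on which $f$ therefore has integral at least $D_i/4$. The windows of different groups are disjoint, and (ii) follows.

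Part (iii) is the usual argument for the one-sided maximal function. For $\theta\ge0$, let $S(\theta)$ be the total time $\sum(u_v-u_{v^-})$ spanned by the edges $v\preceq z$ with $\rho_v^{\rm init}>\theta$. Always $S(\theta)\le u_z$. We claim that $S(\theta)\le\len(0,z)/\theta$ for $\theta\ge\rho_0$.

Take the last such edge $v$. It has an ancestor $a$ with $u_v-u_a<\len(a,v)/\theta$. Select the path from $a$ to $v$, and repeat on the path from $0$ to $a$. The selected paths are edge-disjoint and contain all edges counted in $S(\theta)$, which proves the claim. Therefore
\[
\sum_{0\prec v\preceq z}\lambda_v^{\rm init}=\int_0^1S(\theta)\,d\theta\le\rho_0u_z+\len(0,z)\ln(1/\rho_0).\qedhere
\]
\end{proof}

\subsection{Bounding the Prizes of a Walk}

Lemma~\ref{lem:chase}(i) follows from the next two claims.

\begin{claim}
If a walk of length $\Lambda$ collects $Q$, then some node has score at least $Q-(L^2+1)\Lambda$.
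\end{claim}

\begin{proof}
Let $X$ be the set of steps whose prize the walk collects. Put $a_0:=0$. As long as possible, let $a_{i+1}$ be the first step $s\in X$ after $a_i$ with $d(r_{a_i},r_s)\le u_s-u_{a_i}$. By induction each $a_i$ is a node and is admissible in step $a_{i+1}$. Hence
\[
\score(a_{i+1})\ge\score(a_i)+p_{a_{i+1}}-L^2d(r_{a_i},r_{a_{i+1}}),
\]
and the last of these nodes has score at least $\sum_{i\ge1}p_{a_i}-L^2\Lambda$.

Consider the steps of $X$ that are skipped after $a_i$ and before $a_{i+1}$ (or before the end), and let $b$ be the last of them. Their prizes sum to at most $u_b-u_{a_i}<d(r_{a_i},r_b)$. This is at most the distance the walk travels between steps $a_i$ and $b$. So all skipped prizes sum to at most $\Lambda$.
\end{proof}

\begin{claim}
Every node $z$ has $\score(z)\le\big((1+\eta)P+\eta U\big)/m$.
\end{claim}

\begin{proof}
By~\eqref{eq:flow} and Claim~\ref{cl:abel}, every edge $v$ satisfies
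\[
\int(V_v-V_{v^-})=\int\lambda_v\,g'(x_v)\,\dot x_v\le g(m)\,\lambda_v^{\rm init}.
\]
We sum this over the path from $0$ to $z$. At any moment, the integrands add up to $V_{z'}-V_0$, where $z'$ is the last node of the path created so far. We always have $V_{z'}\ge0$, and $V_{z'}=1$ in the steps that lie on the path. By Lemma~\ref{lem:speed}(iii),
\[
\sum_{0\prec v\preceq z}p_v-\int V_0\le g(m)\big(\rho_0U+L\cdot\len(0,z)\big)\le\frac{\eta U}m+L^2\cdot\len(0,z),
\]
where we used $g(m)\le m$ and $g(m)\le1+\ln m\le L$. Finally, $\int V_0\le(1+\eta)P/m$ by Claim~\ref{cl:root}.
\end{proof}

\subsection{Bounding the Fractional Movement}

We now bound the movement of mass, measured in the true distances.

\begin{lemma}\label{lem:move}
$\sum_vd_v\int|\dot x_v|=O(L^2)\cdot P$.
\end{lemma}

\begin{proof}
Fix a moment of the pull to $s$. Since $y_s\le1+\eta$, we have $c_s\le2$. Call a node $v$ \emph{active} if $x_v>0$ or $v\preceq s$. Inactive edges have $\dot x_v=0$. Below, the index $e$ ranges over active edges. Define
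\[
E:=\sum_ec_e\,V_{e^-}\ln\frac{\rho_e}{\rho_{e^-}},
\]
whose terms are nonnegative by Lemma~\ref{lem:speed}(i).

An active node $z\ne s$ with $V_z>0$ has $y_z=0$, and so it has an active child. By subadditivity of $c$, every active node $z\ne s$ thus satisfies $c_zV_z\le\sum_{e:\,e^-=z}c_eV_z$. Let $\gamma$ be any nonnegative function on the nodes, and let $v\prec s$. Multiplying by $\gamma_z$ and summing over the active nodes $z\succeq v$ other than $s$ gives
\[
\gamma_vc_vV_v+\sum_{e\succ v}\gamma_ec_eV_e-\gamma_sc_s\le\sum_{e\succ v}\gamma_{e^-}c_eV_{e^-}.
\]
By~\eqref{eq:flow}, this can be rewritten as
\begin{equation}\label{eq:key}
\gamma_vc_vV_v+\sum_{e\succ v}\gamma_e\lambda_e\dot x_e\ \le\ \gamma_sc_s+\sum_{e\succ v}c_eV_{e^-}\,(\gamma_{e^-}-\gamma_e).
\end{equation}
We use this inequality twice.

\medskip\noindent\textbf{The Quantity $E$ Is Small on Average.}
Take $v=0$ and $\gamma_z=\ln(\rho_z/\rho_0)\in[0,L]$. Then~\eqref{eq:key} gives $\sum_e\gamma_e\lambda_e\dot x_e\le2L-E$. The coefficients $\gamma_e\lambda_e$ never increase. By Claim~\ref{cl:abel} with $F(x)=x$, the left side has a nonnegative integral. Hence
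\begin{equation}\label{eq:E}
\int E\le2LP .
\end{equation}

\noindent\textbf{Heavy Ancestors Have Low Voltage.}
Take any $v\prec s$ and $\gamma_z=1/\rho_z$. Then $\gamma_e\lambda_e=u_e-u_{e^-}$. The leaf $s$ is the latest node, and it is the only node that gains mass. Therefore
\[
\sum_{e\succ v}(u_e-u_{e^-})\,\dot x_e=\sum_{z\succeq v}(u_z-u_v)\,\dot y_z\ \ge\ (u_s-u_v)\sum_{z\succeq v}\dot y_z=(u_s-u_v)\,\dot x_v\ \ge\ 0 .
\]
Drop this sum from~\eqref{eq:key} and multiply by $\rho_v$. Since $\rho_v\le\rho_s$ and $\rho_v\le\rho_{e^-}\le\rho_e$, we get
\begin{equation}\label{eq:volt}
c_vV_v\le c_s+\sum_{e\succ v}c_eV_{e^-}\Big(1-\frac{\rho_{e^-}}{\rho_e}\Big)\le2+E .
\end{equation}

\noindent\textbf{The Movement.}
Let $0=v_0,v_1,\dots,v_n=s$ be the path to $s$. The values $c_{v_i}$ are nonincreasing in $i$ and lie in $[1,m]$. Summation by parts and~\eqref{eq:volt} give
\begin{align*}
\sum_{i=1}^n\lambda_{v_i}\dot x_{v_i}=\sum_{i=1}^nc_{v_i}(V_{v_i}-V_{v_{i-1}})
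&\le c_s+\sum_{i=1}^{n-1}c_{v_i}V_{v_i}\Big(1-\frac{c_{v_{i+1}}}{c_{v_i}}\Big)\\
&\le2+(2+E)\ln m .
\end{align*}
As only $s$ gains mass, $0\le\dot x_{v_1}\le\dots\le\dot x_{v_n}$. So this vector of rates is a nonnegative combination of indicators of suffixes of the path. Lemma~\ref{lem:speed}(ii) then yields
\[
\sum_vd_v\,(\dot x_v)^+=\sum_{i=1}^nd_{v_i}\dot x_{v_i}\le4\sum_{i=1}^n\lambda_{v_i}\dot x_{v_i}\le8+4(2+E)L .
\]
By~\eqref{eq:E}, the integral of the right side is $O(L^2)\cdot P$. Each $x_v$ starts at zero and stays nonnegative, so its total decrease is at most its total increase.
\end{proof}

\subsection{Rounding the Fractional Solution}\label{sec:round}

The $m$ servers sit at nodes of the tree, initially all at the root. Let $N_v$ be the number of servers in the subtree of $v$. Call $v$ \emph{short} if $x_v\ge N_v+1+\eta$, and \emph{overfull} if $x_v<N_v$. Servers move only when the caller orders it. At that moment $x_s=1+\eta$ and $N_s=0$, so the new leaf $s$ is short.

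\begin{claim}\label{cl:path}
Some server has a tree path to $s$ that goes up only along overfull edges, and then down only along short edges.
\end{claim}

\begin{proof}
The root is not short, as $x_0=N_0=m$. Let $v$ be the lowest ancestor of $s$ that is not short, and let $v'$ be its child towards $s$. If a server sits at $v$, we are done. Otherwise $x_v-N_v\ge\sum_{z:\,z^-=v}(x_z-N_z)$. Since $x_v-N_v<1+\eta\le x_{v'}-N_{v'}$, some other child of $v$ is overfull. An overfull node either holds a server or has an overfull child. So we can descend along overfull edges until we find a server.
\end{proof}

\Chase{} moves this server to $s$. To bound the cost, we use the potential
\[
\Phi:=\sum_{v\ne0}d_v\,\psi(N_v,x_v),\qquad\psi(N,x):=(x-N-1)^++\mathbf 1[N\ge1]\cdot(N+\eta-x)^+ .
\]
It is nonnegative, starts at zero, and is unaffected by new leaves. The two terms of $\psi$ are never both positive, so $\psi$ is $1$-Lipschitz in $x$. By Lemma~\ref{lem:move}, the pulls increase $\Phi$ by $O(L^2)\cdot P$ in total.

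On a short edge, adding a server changes $\psi$ from $x-N-1\ge\eta$ to $(x-N-2)^+$. On an overfull edge, removing a server changes $\psi$ from $N+\eta-x\ge\eta$ to at most $(N-1+\eta-x)^+$. In both cases $\psi$ drops by at least $\eta$. By Claim~\ref{cl:path} and the triangle inequality, each move decreases $\Phi$ by at least $\eta$ times its distance. This proves Lemma~\ref{lem:chase}(ii).

\medskip\noindent\textbf{Running Time.}
Request $t$ takes $O(t+\log(2+P))$ steps, which is polynomial by~\eqref{eq:P}. So the trees have polynomial size, and each pull has polynomially many linear pieces. The rates on a piece solve a linear system determined by the lengths $\lambda_v$ and the integers $c_v$. The lengths are given by~\eqref{eq:speed} in terms of distances and durations, so the rates have polynomial bit length. Each piece therefore multiplies the common denominator of all masses and prizes by an integer of polynomial bit length. Thus the algorithm can be run exactly in polynomial time, and the proof of Theorem~\ref{thm:kraft} is complete.

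\section{Optimal Algorithms for the Uniform Metric}\label{sec:uniform}

In this section we prove Theorem~\ref{thm:uniform}. Class $j$ has $m_j\ge(1+\eps)\ell k_j$ servers. It uses a fixed star whose leaves are the points of $M$, with all lengths equal to $W_j$ and with mass $m_j$ initially at the center. Let $x_j(v)$ be its mass at the point $v$. On a request $r$, all classes pull mass to $r$ simultaneously, as in \S\ref{sec:pull}, until a stopping rule holds (possibly at once). Let $P$ be the total prize. The running time is polynomial as before.

\begin{lemma}\label{lem:star}
Suppose there are at most $\ell$ classes, that $\sum_jx_j(r)\le(1+\eps/2)\ell$ during every pull to $r$, and that $x_j(v)\le X$ always, where $X\ge1$. Then
\[
P\le\frac4\eps\,(1+\ln X)\Big(\OPT+\sum_jW_jk_j\Big)\qquad\text{and}\qquad\sum_{j,v}W_j\int|\dot x_j(v)|\le5\ell P .
\]
\end{lemma}

\begin{proof}
Consider a maximal interval in which an offline server of class $j$ stays at a point $v$, and let $V$ denote the voltages of class $j$. By~\eqref{eq:flow}, over this interval the server collects at most $\int V_v\le W_j\,g(X)+\int V_0$. We sum over all intervals and servers. By Claim~\ref{cl:root},
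\[
P\le g(X)\Big(\OPT+\sum_jW_jk_j\Big)+\sum_j\frac{k_j}{m_j}\int x_j(r).
\]
The last term is at most $\frac{1+\eps/2}{1+\eps}P\le(1-\eps/4)P$, which gives the first bound.

For the second, only the leaf $r$ gains mass, and $\sum_jW_j\dot x_j(r)\le\sum_j(x_j(r)+1)\le5\ell/2$. The total decrease at a leaf is at most its total increase.
\end{proof}

\noindent\textbf{The Deterministic Algorithm.}
We stop when $x_j(r)\ge1+\eps/2$ for some $j$. Lemma~\ref{lem:star} applies with $X=1+\eps/2$. We keep a server of class $j$ at $v$ from the moment $x_j(v)$ reaches $1+\eps/2$ until it next drops to $1$. This serves every request and needs at most $m_j$ servers. Each placement is paid for by an increase of $\eps/2$ in $x_j(v)$. So the cost is at most $10\ell P/\eps$, and the ratio is $O(\ell/\eps^2)$.

\medskip\noindent\textbf{The Randomized Algorithm.}
We round the weights up to powers of two and merge classes of equal weight, losing a factor of $2$. This preserves $m_j\ge(1+\eps)\ell k_j$. Number the classes by increasing weight, so that $\sum_{j\le i}W_j\le2W_i$. We stop when $\sum_jx_j(r)\ge X:=(1+\eps/2)\ell$, so Lemma~\ref{lem:star} applies again. Define
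\[
z_j(v):=\frac2{\eps\ell}\,(x_j(v)-1)^+,\qquad\qquad Z_j(v):=\sum_{i\ge j}z_i(v).
\]
As in the rounding for parking permits~\cite{Mey05}, we draw one uniform threshold $\theta\in(0,1]$. After each pull, we keep a server of class $j$ at every point $v$ with $Z_{j+1}(v)<\theta\le Z_j(v)$.

Such a point has $x_j(v)>1$, so $m_j$ servers suffice. The stopping rule gives $Z_1(r)\ge\frac2{\eps\ell}(X-\ell)=1$, so the request is served. Let $\Delta$ denote the change during one request. The point $v$ newly needs a server of class $j$ with probability at most $|\Delta Z_j(v)|+|\Delta Z_{j+1}(v)|\le2\sum_{i\ge j}|\Delta z_i(v)|$. Hence the total expected cost is at most
\[
4\sum_{i,v}W_i\int|\dot z_i(v)|\le\frac8{\eps\ell}\cdot5\ell P=\frac{40P}\eps .
\]
The ratio is $O(\eps^{-2}\log(2\ell))$, which proves Theorem~\ref{thm:uniform}.

\section{Discussion}

We have located the augmentation factor at which deterministic \wtd{} becomes polylogarithmically competitive, and shown that above it one efficient algorithm works on all metrics. We close with some open questions.
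\begin{enumerate}
\item The lower bound of \S\ref{sec:below} uses an adaptive adversary. Can a randomized algorithm, with unlimited running time, be polylogarithmically competitive with a constant number of copies of each server?
\item With a sufficiently large multiple of $\log k$ copies, Theorems~\ref{thm:copies} and~\ref{thm:any} place the deterministic ratio on general metrics between $\Omega(\log k/\log\log k)$ and $O(\log^5k)$. What is the right exponent?
\item On the uniform metric, randomization reduces the dependence on the number of classes from $\ell$ to $\log\ell$. Does it do so on general metrics?
\end{enumerate}

\end{document}
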